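\documentclass[leqno,12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{note}[equation]{Note}

\newcommand{\ip}[2]{\langle #1,#2 \rangle}
\newcommand{\pf}{\noindent{\bf Proof\ \ }}
\newcommand{\finpf}{\hfill{$\Box$}\par\bigskip}
\newcommand{\R}{{\bf R}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\inte}{\operatorname{int}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\PosSLP}{\mathrm{PosSLP}}

\begin{document}
\title{\textbf{\normalsize
A DOUBLY LOGARITHMIC CONDITION BOUND\\ FOR SECOND-ORDER CONIC SYSTEMS}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent {\bf Key words:} condition number, distance to ill-posedness,
second-order cone, central path, exact feasibility, arithmetic complexity \\
{\bf AMS 2020 Subject Classification:} \\
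Primary: 90C25, 90C60 \\
Secondary: 90C31, 90C51, 68Q25

\begin{abstract}
The standard bounds on the work needed to solve a conic linear system are
linear in $\log C$, where $C$ is the reciprocal of the relative distance to
ill-posedness. For products of second-order cones of total dimension $n$, we
give a deterministic algorithm using $(n+\log\log C)^{O(\log n)}$ arithmetic
operations. As a consequence, the feasibility of any rational second-order
cone program can be decided exactly in quasi-polynomially many arithmetic
operations. Under quasi-polynomial reductions, this problem is equivalent to
finding the sign of an integer given by a straight-line program.
\end{abstract}

\section{Introduction}
Let $K \subset \R^n$ be a product of $k$ second-order cones, each written in
the rotated form
\[
\Big\{ (x_-,x_\circ,x_+) \in \R \times \R^d \times \R :
x_-,x_+ \ge 0,~~2x_-x_+ \ge \|x_\circ\|^2 \Big\}.
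\]
The dimension $d \ge 0$ may vary from block to block. Systems over $K$ express
linear and convex quadratic inequalities, Euclidean norm bounds, geometric
means and $2 \times 2$ semidefinite constraints. In the terminology of Lewis
\cite{Lew04}, a linear map $A:\R^n \to \R^m$ (where $m<n$) is {\em well-posed}
when $AK=\R^m$. Write $\rho(A)$ for the distance from $A$ to the boundary of
the set of such maps, and $C(A)=\|A\|/\rho(A)$ for the condition number. When
$\rho(A)>0$, exactly one of the systems
\begin{equation} \label{systems}
Ax=0,~~x \in \inte K \qquad\mbox{and}\qquad A^Ty \in \inte K
\end{equation}
has a solution. We ask how much work is needed to find it.

This question is the original reason for studying $\rho(A)$ and the structured
versions characterized in \cite{Lew04}. Renegar \cite{Ren95} bounded the work
by a polynomial in the dimension times $\log C(A)$, and later bounds
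\cite{Pen00,Cuc15} have the same form. For linear programming the dependence
on $C(A)$ may be dispensable: OpenAI has recently announced a strongly
polynomial algorithm (see the account in \cite{LP26}). For curved cones the
factor $\log C(A)$ is a more serious matter, because it can be exponential in
the length of the input. Khachiyan's system $x_1 \ge 2$, $x_{i+1} \ge x_i^2$
is the standard example \cite{Pat24}.

For this reason the complexity of exact feasibility is a well-known open
problem for second-order and semidefinite programs \cite{Ram97}. To our
knowledge, all previous bounds for general second-order systems are
exponential, even if arithmetic has unit cost. The algebraic methods of
\cite{Por97,Gri05} are polynomial only when the dimension or the number of
cones is fixed. In the other direction, Tarasov and Vyalyi \cite{Tar08} showed
that exact feasibility is at least as hard as $\PosSLP$ \cite{All09}, the
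problem of deciding whether a straight-line program with operations
$+,-,\times$ and input $1$ computes a positive integer.

Our argument has three parts. First, we attach two numbers to each block, its
{\em scales}, and show that a central path can be followed at doubly
logarithmic cost for as long as the scales stay roughly constant. This is a
second-order counterpart of long-step results for linear programming
\cite{Vav96,Mon04,Dad22}. Unlike local superlinear convergence results such as
\cite{Luo98}, it needs no regularity assumption. Secondly, we guess the scales
of the point we want, and start a path from the guess. Either the path arrives
quickly, or we learn one coordinate in which the guess is not at its most
deficient. Cuts of this kind occur in Chubanov's method for linear systems
\cite{Chu15}. Thirdly, we show that quasi-polynomially many such answers
suffice to reach a good guess.

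The last part owes two ideas to recent work. One is a recursion of logarithmic
depth on the size of the set of nearly maximal coordinates, which comes from
OpenAI's algorithm for mean-payoff games \cite{OAI26}; see also \cite{Sol26}.
The other is to search for a scaling by assigning wealth to candidate values,
as in OpenAI's linear programming algorithm, which we know only through the
descriptions in \cite{LP26,Com26}. In a game or a fixed-point problem, each
evaluation gives a direction for every coordinate, whereas our paths reveal a
single index. We therefore prove the search theorem we need, and use no result
from those papers.

We obtain the following conclusions.
\begin{itemize}
\item
A deterministic algorithm solves the alternative (\ref{systems}) using
\[
\big(n+\log\log C(A)\big)^{O(\log n)}
\]
arithmetic operations and comparisons.
\item
For rational data of binary length $B$, with no assumption on conditioning,
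feasibility of $Ax=b$, $x \in K$ can be decided using $B^{O(\log B)}$ such
operations. The problem has a quasi-polynomial Turing algorithm if and only if
$\PosSLP$ does.
\item
Every strictly feasible rational system of this form has a solution computed
by a straight-line program of polynomial length. For second-order cones, this
gives the kind of short description of exponentially long solutions sought in
\cite{Pat24}.
\end{itemize}
We do not obtain a polynomial operation count, and the method does not cover
semidefinite blocks of order three or more.

\section{Central pairs}
An {\em operation} is one of $+,-,\times,\div$ or a comparison, performed
exactly on real numbers. Constants implied by $O(\cdot)$ and $\Omega(\cdot)$
are absolute, and iterated logarithms are read as being at least $1$. We use
the standard inner product, for which $K$ is self-dual. Formulas written for
one block apply to each block separately.

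Put $e_-=(1,0,0)$, $e_+=(0,0,1)$ and $e=e_-+e_+$. Then $\|e\|^2=2k \le n$, and
\begin{equation} \label{basic}
x \in K~\Rightarrow~\|x\| \le \ip{e}{x}, \qquad\qquad
\|x\|<1~\Rightarrow~e+x \in \inte K.
\end{equation}
An interior point of a block can be written uniquely as
$x=(a,\,at,\,s+\frac12 a\|t\|^2)$, with $a,s>0$ and $t \in \R^d$. We associate
with it the linear map
\[
g_x\zeta = \Big( a\zeta_-,~~\sqrt{as}\,\zeta_\circ + a\zeta_-t,~~
s\zeta_+ + \sqrt{as}\,\ip{t}{\zeta_\circ} + \tfrac12 a\zeta_-\|t\|^2 \Big).
\]
This map multiplies the form $2\zeta_-\zeta_+-\|\zeta_\circ\|^2$ by $as$, and
sends $e$ to $x$. The maps $g_x$ form a group of automorphisms of $K$, so
$g_{g_xx'}=g_xg_{x'}$. For $\|p\| \le \frac12$ we have
$g_{e+p}=I+Z(p)+O(\|p\|^2)$, where
\[
Z(p)\zeta = \Big( p_-\zeta_-,~~\tfrac12(p_-+p_+)\zeta_\circ+\zeta_-p_\circ,~~
p_+\zeta_+ + \ip{p_\circ}{\zeta_\circ} \Big).
\]
Notice that $Z(p)e=Z(p)^Te=p$. The operator norm of $Z(p)$ is at most
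$2\|p\|$, and its Frobenius norm is at most $\sqrt n\,\|p\|$.

The standard self-concordant barrier $F$ for $K$ is the sum over blocks of
$-\log(as)$. It satisfies
\[
-\nabla F(x) = g_x^{-T}e = \frac{1}{as}(x_+,-x_\circ,x_-), \qquad
\nabla^2F(x) = (g_xg_x^T)^{-1}.
\]
We call $(x,y)$ a {\em central pair} with {\em parameter} $\nu>0$ if
$x \in \inte K$ and $y=-\nu\nabla F(x)$. In that case $y \in \inte K$ and
$\ip{x}{y}=2k\nu$. The {\em scales} of the pair are the $2k$ positive numbers
$w_1,\ldots,w_{2k}$ obtained by listing, for each block,
\[
a=x_- \qquad\mbox{and}\qquad b=y_+=\nu/s.
\]

\begin{lem}[comparison] \label{comparison}
Two central pairs $(x,y)$ and $(x',y')$, with parameters $\nu,\nu'$ and scales
$w,w'$, satisfy
\[
\ip{x'}{y}+\ip{x}{y'} \ge
\sum_i \Big( \nu\frac{w_i'}{w_i} + \nu'\frac{w_i}{w_i'} \Big).
\]
\end{lem}

\pf
In one block,
\[
\ip{x'}{y} = \frac{\nu}{as}\Big( a's+as'+\tfrac12 aa'\|t-t'\|^2 \Big)
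\ge \nu\frac{a'}{a}+\nu'\frac{b}{b'}.
\]
Exchange the two pairs, add, and sum over the blocks.
\finpf

Fix a subspace $L \subset \R^n$, given by a basis. For any
$\bar x,\bar y \in \inte K$ and $\nu>0$, there is a unique central pair with
parameter $\nu$ such that $x \in \bar x+L$ and $y \in \bar y+L^\perp$. It
depends smoothly on the data, and $x$ minimizes $\ip{\bar y}{\cdot}/\nu+F$ on
$\bar x+L$. Since $x-\bar x$ and $y-\bar y$ are orthogonal,
\begin{equation} \label{orth}
\ip{x}{\bar y}+\ip{\bar x}{y} = 2k\nu+\ip{\bar x}{\bar y}.
\end{equation}
The {\em Newton decrement} at a point $\tilde x \in (\bar x+L) \cap \inte K$ is
\[
\delta = \min\Big\{ \|g_{\tilde x}^T\tilde y/\nu-e\| :
\tilde y \in \bar y+L^\perp \Big\}.
\]
We need two standard facts \cite[Section 4.1]{Nes04}. If $\delta \le \frac14$,
then $\|g_{\tilde x}^{-1}(x-\tilde x)\| \le 2\delta$, and a Newton step leads
to a point whose decrement is at most $2\delta^2$. Such a step takes $O(n^3)$
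operations. The first fact implies
\begin{equation} \label{close}
g_x = g_{\tilde x}\big(I+O(\delta)\big).
\end{equation}

\section{Long steps} \label{long}
Consider numbers $1 \le \mu<\Lambda$ with $\Lambda \ge c_0n$, where $c_0$ is a
sufficiently large absolute integer. Suppose that $\bar x(\nu)$ and
$\bar y(\nu)$ lie in $\inte K$ and depend affinely on $\nu \in [\mu,\Lambda]$,
with derivatives $\hat x$ and $\hat y$. The corresponding central pairs
$(x,y)$ form a path. We traverse it in the {\em time}
$\tau=\log(\Lambda/\nu)$, and denote time derivatives by dots.

Writing $g=g_x$, we define
\[
p=g^{-1}\dot x+e_+, \qquad v=\|p\|, \qquad E(\tau)=\int_0^\tau v^2.
\]
We call $v$ the {\em speed} and $E$ the {\em energy}. The speed vanishes when
$a$, $b$ and $t$ are stationary in every block, so that only $s=\nu/b$ moves.
We will bound the cost of following the path in terms of its energy.

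Let $D=Z(e_+)=\mbox{Diag}(0,\frac12I,1)$, let $S=I-2D$, and let $\Pi=I-S^2$,
which is the projection onto the middle components. Let $P$ be the orthogonal
projection onto the moving subspace $g^{-1}L$, and put
\[
T=(2P-I)S-\tfrac12\Pi, \qquad\qquad \sigma=\|(I-P)DP\|_F.
\]

\begin{lem}[equations of motion] \label{motion}
With $G=D-Z(p)$ and $h=\ip{x}{\hat y}+\ip{\hat x}{y}$, we have
\begin{align}
\dot p &= Tp+O(v^2), \label{pdot} \\
\dot P &= (I-P)GP+PG^T(I-P), \label{Pdot} \\
v^2 &= \frac{d}{d\tau}\Big( h-\sum_i\log w_i \Big)+\nu\ip{\hat x}{\hat y}.
\label{energy}
\end{align}
Furthermore, $\int_0^\tau\sigma^2 \le n(1+E(\tau))$.
\end{lem}

\pf
The group law gives $\dot g=gZ(p-e_+)=-gG$. Differentiating $x=ge$ and
$y=\nu g^{-T}e$, and using $\dot\nu=-\nu$, we obtain
\begin{equation} \label{first}
\dot x=g(p-e_+), \qquad\qquad \dot y=-\nu g^{-T}(p+e_-).
\end{equation}
Differentiating again shows
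\begin{align*}
g^{-1}(\ddot x+\dot x) &= \dot p+\tfrac12\Pi p+Sp+Z(p)p, \\
-\nu^{-1}g^T(\ddot y+\dot y) &= \dot p+\tfrac12\Pi p-Sp-Z(p)^Tp.
\end{align*}
Now $\ddot x+\dot x=\nu^2\,d^2x/d\nu^2$ lies in $L$, and likewise
$\ddot y+\dot y$ lies in $L^\perp$. Thus $I-P$ annihilates the first right
hand side and $P$ annihilates the second. Adding these two equations gives
(\ref{pdot}).

For fixed $\ell \in L$, the vector $\zeta=g^{-1}\ell$ satisfies
$\dot\zeta=G\zeta$ and $P\zeta=\zeta$. Hence $\dot PP=(I-P)GP$. Since
$\dot P=\dot PP+P\dot P$ and $\dot P$ is symmetric, (\ref{Pdot}) follows.
Consequently
\[
\frac{d}{d\tau}\tr(DP) \ge 2\sigma^2-2\sigma\|Z(p)\|_F \ge \sigma^2-nv^2.
\]
As $0 \le \tr(DP) \le n$, integration proves the last claim.

Finally, $\dot x+\nu\hat x \in L$ is orthogonal to
$\dot y+\nu\hat y \in L^\perp$. By (\ref{first}), this says
\[
\ip{p-e_+}{p+e_-} = \dot h+\nu\ip{\hat x}{\hat y}.
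\]
The left hand side is $v^2+\ip{e_--e_+}{p}$. In each block (\ref{first}) gives
$\dot a/a=p_-$ and $\dot b/b=-p_+$, and we arrive at (\ref{energy}).
\finpf

Small energy alone would still allow the speed to remain at a low level for a
very long time. The next result excludes this.

\begin{lem}[exponential decay] \label{decay}
There is an absolute constant $\epsilon_0 \in (0,1)$ with the following
property. If $\sigma+v \le \epsilon_0$ throughout an interval, then at any
time in the interval at distance at least $\ell$ from both ends we have
$v=O(\exp(-\ell/12))$.
\end{lem}

\pf
The commutator of $P$ and $S$ has norm $O(\sigma)$. Hence $T-T^T=O(\sigma)$
and, because $\Pi S=0$,
\[
\|Tp\|^2 = \|Sp\|^2+\tfrac14\|\Pi p\|^2-\ip{\Pi(2P-I)Sp}{p}
\ge \big(\tfrac14-O(\sigma)\big)v^2.
\]
Moreover $\dot T=O(\sigma+v)$ by (\ref{Pdot}). Consider the function
$q=\ip{p}{Tp}$, and note $|q| \le \frac32v^2$. For small $\epsilon_0$,
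equation (\ref{pdot}) gives
\[
\dot q = 2\|Tp\|^2+O\big((\sigma+v)v^2\big) \ge \tfrac14v^2 \ge \tfrac16|q|.
\]
If $q$ is positive at some time, it therefore grows at rate at least $\frac16$
up to the right end of the interval. If it is negative, then $|q|$ grows at
that rate going backwards to the left end. In either case
$|q|=O(\exp(-\ell/6))$.

We may assume $\ell \ge 1$. Integrating $v^2 \le 4\dot q$ over the next unit
of time gives $\int v^2=O(\exp(-\ell/6))$ there. Since $|\dot v| \le 2v$ by
(\ref{pdot}), the result follows.
\finpf

We now describe a predictor-corrector method, which we call the {\em follower}.
An {\em iterate} consists of a parameter $\nu$ and a point
$\tilde x \in (\bar x(\nu)+L) \cap \inte K$ with decrement at most
$\Lambda^{-2}$. We assume an iterate with $\nu=\Lambda$ is given. One step,
involving a small absolute rational constant $c>0$, runs as follows.
\begin{enumerate}
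\item
Solve the linear system
\[
x' \in \hat x+L, \qquad y' \in \hat y+L^\perp, \qquad
y'+\nu\nabla^2F(\tilde x)x'=-\nabla F(\tilde x).
\]
Put $\tilde g=g_{\tilde x}$, $\tilde p=e_+-\nu\tilde g^{-1}x'$ and
$\tilde v=\|\tilde p\|$.
\item
Choose $V$ with
$\max\{\tilde v,1/\Lambda\} \le V \le 2\max\{\tilde v,\tilde v^2,1/\Lambda\}$,
and put
\[
\gamma=\max\{\mu/\nu,~V/(V+c)\}.
\]
\item
At the parameter $\gamma\nu$, take Newton steps from
$x^+=\tilde x-(1-\gamma)\nu x'$ until the decrement is at most $\Lambda^{-2}$.
\end{enumerate}
The follower stops when $\nu=\mu$. It needs no square roots. Indeed,
$\tilde v^2$ is the value of the quadratic form $\nabla^2F(\tilde x)$ at
$\tilde ge_+-\nu x'$, and so is a rational expression. If $\tilde v \ge 1$ we
take $V=\tilde v^2$, and otherwise we find a suitable power of two by
bisection on the exponent.

\begin{thm}[long steps] \label{steps}
Each step of the follower is well defined, and takes a number of operations
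polynomial in $n$ and $\log\log\Lambda$. An iterate at time $\tau$ is preceded
by $O\big(n^2(1+E(\tau))\log\log\Lambda\big)$ steps.
\end{thm}

\pf
We first examine a single step. Choose $\tilde y \in \bar y(\nu)+L^\perp$ with
$\tilde g^T\tilde y/\nu=e+r$ and $\|r\| \le \Lambda^{-2}$, and put
$y^+=\tilde y-(1-\gamma)\nu y'$. The points $x^+$ and $y^+$ lie in the affine
spaces for the parameter $\gamma\nu$. The linear system says that
$\tilde g^Ty'=e_-+\tilde p$. Using the element
$\Gamma=\mbox{Diag}(1,\sqrt\gamma I,\gamma)$ of our group, we find
\begin{align*}
(\tilde g\Gamma)^{-1}x^+ &= e+(1-\gamma)\Gamma^{-1}\tilde p, \\
(\tilde g\Gamma)^Ty^+/(\gamma\nu) &=
e+\gamma^{-1}\Gamma\big(r-(1-\gamma)\tilde p\big).
\end{align*}
We have $(1-\gamma)\tilde v/\gamma \le c$ and
$\|r\|/\gamma \le (1+c\Lambda)\Lambda^{-2} \le c$, so both right hand sides
are within $2c$ of $e$. Thus $x^+ \in \inte K$ and
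$g_{x^+}=\tilde g\Gamma(I+O(c))$, and the decrement at $x^+$ is $O(c)$. We fix
$c$ so that this is at most $\frac14$. Then $O(\log\log\Lambda)$ Newton steps
suffice.

Next we compare $\tilde v$ with the true speed. If $x_\nu$ and $y_\nu$ are the
derivatives of the exact path with respect to $\nu$, and $\tilde P$ projects
onto $\tilde g^{-1}L$, then
\[
\nu\tilde g^{-1}x' =
\tilde P(e-\tilde g^Ty_\nu)+(I-\tilde P)\,\nu\tilde g^{-1}x_\nu.
\]
By (\ref{close}) and (\ref{first}), each of the two vectors being projected is
within $O(\Lambda^{-2}(v+\sqrt k))$ of $e_+-p$. The same bound therefore holds
for $\|\tilde p-p\|$, and so
\begin{equation} \label{V}
V=O\big(\max\{v,v^2,1/\Lambda\}\big).
\end{equation}
Every step, except one ending at $\nu=\mu$, lasts for the time $\log(1+c/V)$.
We ignore that one exception.

Consider a step starting with speed $v \ge 1$. It lasts $\Omega(1/v^2)$, and
by (\ref{pdot}) the speed stays above $v/2$ for a time $\Omega(1/v)$. The step
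thus uses energy $\Omega(1)$, so there are $O(E(\tau))$ such steps. Every
other step lasts $\Omega(1)$.

Divide $[0,\tau]$ into unit intervals and a remainder. Call a unit interval
{\em busy} if $\sigma+v>\epsilon_0$ somewhere in it. By (\ref{pdot}) and
(\ref{Pdot}), the function $\sigma+v$ is $O(\sqrt n)$-Lipschitz wherever it is
at most $1$. Each busy interval therefore contributes $\Omega(n^{-1/2})$ to
$\int(\sigma+v)^2$. By Lemma \ref{motion}, there are $O(n^{3/2}(1+E(\tau)))$
busy intervals. Only $O(1)$ steps with $v<1$ start in each of them, or in the
remainder.

The rest of $[0,\tau]$ consists of $O(n^{3/2}(1+E(\tau)))$ intervals to which
Lemma \ref{decay} applies. Suppose a step starts in one of these, at distance
$\ell$ from the nearer end. Since $\ell \le \log\Lambda$, that lemma and
(\ref{V}) give $V=O(\exp(-\ell/12))$, so the step lasts $\Omega(1+\ell)$. Thus
$1+\ell$ increases geometrically from step to step in the first half of the
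interval, and decreases geometrically in the second half. Hence
$O(\log\log\Lambda)$ steps start in the interval.
\finpf

\section{Testing a guess}
Fix a number $\mu \ge c_0n$, and put $M=8k\mu$ and $\Lambda=M^2$. The
{\em target} is the central pair $(x^*,y^*)$ with parameter $\mu$ satisfying
\[
x^* \in e+L, \qquad\qquad y^* \in e+L^\perp.
\]
It exists for every subspace $L$. An {\em approximate target} is a point of
$(e+L) \cap \inte K$ whose decrement for these data is at most $\Lambda^{-2}$.

\begin{lem}[interior solutions] \label{interior}
Suppose $L$ contains a point $x \in e+K$ with $\ip{e}{x} \le \mu/4$. Then
$\tilde x-e \in L \cap \inte K$ for every approximate target $\tilde x$.
\end{lem}

\pf
With $g=g_{x^*}$, the first implication in (\ref{basic}) gives
\[
\mu\|g^{-1}e\| \le \mu\ip{e}{g^{-1}e} = \ip{y^*}{e} \le \ip{y^*}{x}
= \ip{e}{x} \le \mu/4.
\]
By (\ref{close}) we deduce $\|g_{\tilde x}^{-1}e\|<1$. Hence
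$\tilde x-e=g_{\tilde x}(e-g_{\tilde x}^{-1}e)$ lies in $\inte K$.
\finpf

Equation (\ref{orth}) shows
\begin{equation} \label{size}
\ip{e}{x^*+y^*} = 2k\mu+2k \le M/2.
\end{equation}
In each block we have $x^*_-y^*_- \ge \mu$ and $x^*_+y^*_+ \ge \mu$. The scales
$w^*_i$ of the target therefore lie in $[1/(4k),M/2]$. We record their orders
of magnitude in an integer vector $\xi$, with one extra coordinate:
\[
\xi_0=0, \qquad \xi_i=\lfloor\log_2w_i^*\rfloor \quad (i=1,\ldots,2k).
\]
Any two entries of $\xi$ differ by at most $\log_2\Lambda$. In particular,
$\xi$ has only $O(k\log\log\mu)$ binary digits.

\begin{thm}[trial] \label{trial}
There is a procedure that, given $L$, $\mu$ and an integer vector
$z=(z_0,\ldots,z_{2k})$, returns either an approximate target or an index $i$
satisfying
\begin{equation} \label{flag}
\xi_i-z_i < \max_j\,(\xi_j-z_j).
\end{equation}
Its number of operations is polynomial in $n$, $\log\log\mu$ and the binary
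length of $z$. In particular, for $z=\xi$ it returns an approximate target.
\end{thm}

\pf
By subtracting a constant we may assume $z_0=0$. For $i \ge 1$ put
\[
\omega_i=2^{z_i}, \qquad u_i^*=w_i^*/\omega_i, \qquad\mbox{and let}\qquad
U=\max\{1,u_1^*,\ldots,u_{2k}^*\}.
\]
An index $i \ge 1$ satisfies (\ref{flag}) if $u_i^* \le U/2$, and the index $0$
does so if $U \ge 2$. Thus we may return $i$ if $\omega_i>M$, and return $0$ if
some $\omega_i<1/(8k)$. From now on suppose $1/(8k) \le \omega_i \le M$ for
all $i$.

Let $(x^0,y^0)$ be the central pair with parameter $\Lambda$, scales $\omega$
and zero middle components. In a block with guessed scales $\alpha,\beta$, it is
\[
x^0=(\alpha,0,\Lambda/\beta), \qquad\qquad y^0=(\Lambda/\alpha,0,\beta).
\]
For $\theta \in [0,1]$ consider the data
\[
\nu=(1-\theta)\mu+\theta\Lambda, \qquad
\bar x=(1-\theta)e+\theta x^0, \qquad \bar y=(1-\theta)e+\theta y^0.
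\]
They define a path of the kind studied in Section \ref{long}, leading from
$(x^0,y^0)$ to the target. Along it, write $u_i=w_i/\omega_i$.

We run the follower from $x^0$, and return its iterate if it reaches $\nu=\mu$.
At each earlier iterate we compute the ratios $\tilde u_i$ corresponding to the
central pair $(\tilde x,-\nu\nabla F(\tilde x))$. By (\ref{close}), they are
within a factor $2$ of the $u_i$. If some $\tilde u_i<1/(100k^2)$ we return
$i$. Otherwise, if some $\tilde u_i>60k$ we return $0$.

To analyse this procedure, put $H=\ip{x}{y^0}+\ip{x^0}{y}$. The formulas for
$x^0$ and $y^0$ give
\begin{equation} \label{H}
H \le \Lambda\sum_iu_i+M\ip{e}{x+y}, \qquad\qquad
\ip{e}{x^0+y^0} \le 18k^2\Lambda.
\end{equation}
Since $\nu \ge \max\{1,\theta\Lambda\}$, equation (\ref{orth}) then shows
\begin{equation} \label{one}
(1-\theta)\ip{e}{x+y}+\theta H \le 24k^2\nu.
\end{equation}
We may also apply (\ref{orth}) with $(1-\theta)x^*+\theta x^0$ and
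$(1-\theta)y^*+\theta y^0$ in place of $\bar x$ and $\bar y$, as they define
the same affine spaces. By (\ref{size}) and (\ref{H}), the value of $H$ at the
target is at most $(2kU+1)\Lambda$. Hence
\[
(1-\theta)\big(\ip{x}{y^*}+\ip{x^*}{y}\big)+\theta H
\le 4k\nu+(2kU+1)\theta\Lambda \le 7kU\nu.
\]
The comparison lemma (\ref{comparison}) now gives, for each $i \ge 1$,
\begin{equation} \label{two}
(1-\theta)\Big( \nu\frac{u_i^*}{u_i}+\mu\frac{u_i}{u_i^*} \Big)
+\theta\Lambda u_i \le 7kU\nu.
\end{equation}

We check that a returned index satisfies (\ref{flag}). Suppose first
$\tilde u_i<1/(100k^2)$, so $u_i<1/(50k^2)$. The comparison lemma shows
$H \ge \nu/u_i$, so (\ref{one}) forces $\theta<\frac12$. Then (\ref{two}) gives
$u_i^* \le 14kUu_i \le U/2$. Suppose instead $\tilde u_i>60k$, so $u_i>30k$.
The left hand side of (\ref{two}) is at least $\nu u_i/U$, so $U^2>30/7$ and
$U>2$. In both cases the answer is correct.

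It remains to count the steps. Consider an iterate at which the procedure
continues, so that $1/(200k^2) \le u_i \le 120k$ for all $i$. We claim
$H=O(k^2\Lambda)$ there. If $\theta\Lambda \ge \mu$, then
$\nu \le 2\theta\Lambda$ and the claim follows from (\ref{one}). Otherwise
$\nu \le 2\mu$ and $\theta \le \frac12$, so (\ref{one}) gives
$\ip{e}{x+y} \le 96k^2\mu$, and the claim follows from (\ref{H}).

Our path has $\hat x=(x^0-e)/(\Lambda-\mu)$ and $\hat y=(y^0-e)/(\Lambda-\mu)$.
In the notation of Lemma \ref{motion}, therefore,
\[
h(\tau) \le \frac{H}{\Lambda-\mu}, \qquad
-h(0) \le \frac{18k^2\Lambda}{\Lambda-\mu}, \qquad
\ip{\hat x}{\hat y} \le \frac{2k\Lambda+2k}{(\Lambda-\mu)^2}.
\]
Since $\int_0^\tau\nu \le \Lambda$, integrating (\ref{energy}) gives
$E(\tau) \le O(k^2)-\sum_i\log u_i=O(k^2)$. By Theorem \ref{steps} (long
steps), this iterate is preceded by $O(n^4\log\log\mu)$ steps, as required.
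\finpf

\section{Searching for the scales}
This section is purely combinatorial. Let $\xi \in \Z^N$ be an unknown vector,
with $N \ge 2$. The {\em spread} of a vector is the difference between its
largest and smallest entries. The {\em rank} of an index $i$ at a point
$z \in \Z^N$ is the number of indices $l$ with
\[
\xi_l-z_l > \xi_i-z_i.
\]
An {\em $r$-oracle} is a procedure that, given $z$, either halts the whole
computation or returns an index of rank at least $r$ at $z$. Theorem
\ref{trial} provides a $1$-oracle that halts when it finds an approximate
target. No index has rank $N$, so an $N$-oracle must halt. We build one by
increasing $r$ repeatedly, using multiplicative weights \cite{Lit94}.

We will use the following result of \cite{Ahu03}. Given convex functions
$f_{il}$ of an integer variable, the sum $\sum f_{il}(d_i-d_l)$ can be
minimized over the integer vectors $d$ in a box, with a number of evaluations
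and an amount of further work polynomial in $N$ and the logarithm of the width
of the box.

\begin{lem}[rank amplification] \label{amplify}
Suppose we are given an $r$-oracle with $1 \le r \le N$, a point $z \in \Z^N$,
and an integer bound $R \ge 2$ on the spread of $\xi-z$. Unless the oracle
halts, we can find an index of rank greater than $9r/8$ at $z$. This takes
$O(N^3\log(NR))$ calls, at points $z'$ for which $\xi-z'$ has spread at most
$(N+1)R$, and further time polynomial in $N$ and $\log R$.
\end{lem}

\pf
For each index $j$ we maintain a table, whose purpose is to refute the
hypothesis that $j$ has rank at most $9r/8$ at $z$. Table $j$ holds a positive
weight $W_{il}(c)$ for each pair of distinct indices $i,l$ and each integer
$|c| \le R$. We regard $W_{il}(c)$ and $W_{li}(-c)$ as the same entry. All
entries start at $1$, so their initial sum is at most $\Theta=3N^2R$.

For this table, define $\alpha_{ij}=\frac14$ and $\alpha_{ji}=\frac34$ when
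$i \ne j$, and $\alpha_{il}=\frac12$ when neither index is $j$. Its
{\em proposal} $d^j$ is an integer minimizer of
\[
f(d)=\sum_{i<l}\sum_c W_{il}(c)
\max\big\{ \alpha_{il}(c-d_i+d_l),~\alpha_{li}(d_i-d_l-c) \big\},
\]
translated so that $d^j_j=0$. If two consecutive entries of $d$, in sorted
order, differ by more than $R$, then narrowing that gap by one decreases $f$.
Hence minimizers exist and satisfy $|d^j_i| \le NR$.

To {\em charge} table $j$ at an index $i$ is to multiply each entry
$W_{il}(c)$, for $l \ne i$, by
\[
1+\epsilon\big(\chi_{il}(c)-\alpha_{il}\big),
\qquad\mbox{where}\qquad \epsilon=\tfrac{1}{32}, \quad
\chi_{il}(c)=
\begin{cases} 1 & (c<d^j_i-d^j_l) \\ 0 & (\mbox{otherwise}), \end{cases}
\]
and then to recompute its proposal. Decreasing $d^j_i$ by one would change $f$
by $-\sum_{l,c}W_{il}(c)(\chi_{il}(c)-\alpha_{il})$, and this is nonnegative by
minimality. So a charge never increases the sum of the entries, and every
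entry stays at most $\Theta$.

The algorithm repeats the following round. It forms the componentwise maximum
$d=\max_jd^j$, which satisfies $0 \le d_i \le NR$, and calls the oracle at
$z+d$. Let $i$ be the answer. If $d_i=0$, it charges table $i$ at $i$.
Otherwise it charges at $i$ one table $j$ with $d^j_i=d_i$; necessarily
$j \ne i$. As soon as some table $j$ has been charged more than
$1400N^2\lceil\log_2\Theta\rceil$ times, the algorithm returns $j$.

The bound on the number of calls is clear. Each function $W_{il}$ is constant
on intervals, and a charge adds at most one interval and $O(1)$ bits to each
value. Thus the tables can be stored, and $f$ evaluated and minimized, in the
stated time.

To prove correctness, suppose $j$ has rank at most $9r/8$ at $z$. We bound the
number of charges to table $j$. Put
\[
\zeta_i=(\xi_i-z_i)-(\xi_j-z_j), \qquad \eta_i=\max\{\zeta_i,0\}, \qquad
J=\{i:\zeta_i>0\},
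\]
so $|J| \le 9r/8$. We follow the entries $W^*_{il}=W_{il}(\eta_i-\eta_l)$. In a
charge at $i$, say that $l$ {\em wins} if $\chi_{il}(\eta_i-\eta_l)=1$, that
is, if
\[
\eta_l-d^j_l > \eta_i-d^j_i.
\]
At such a charge we have $d^j_i=d_i$, and at least $r$ indices $l$ satisfy
$\zeta_l-d_l>\zeta_i-d_i$. We distinguish two cases.
\begin{enumerate}
\item[(a)]
Suppose $\zeta_i \ge d_i$. Then $i \in J \cup \{j\}$, because $d_i>0$ unless
$i=j$. Each of the $r$ indices has $\zeta_l>d_l \ge 0$, so lies in $J$, and it
wins because $d^j_l \le d_l$.
\item[(b)]
Suppose $\zeta_i<d_i$. Then $i \ne j$ and $d_i>0$, so $\eta_i<d^j_i$. Hence $j$
wins.
\end{enumerate}
Now consider the potential
\[
\Psi = r\sum_{i \in J}\log W^*_{ij}+\sum_{i,l \in J,~i<l}\log W^*_{il}.
\]
It starts at $0$ and never exceeds $2r^2\log\Theta$. We use the inequality
$\log(1+\epsilon t) \ge \epsilon(t-\epsilon)$ for $|t| \le 1$. In a charge at
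$i \in J$, the winners carry total coefficient at least $r$ in either case. So
$\Psi$ increases by at least
\[
\epsilon\Big( r-r\big(\tfrac14+\epsilon\big)
-\tfrac{9r}{8}\big(\tfrac12+\epsilon\big) \Big) > \frac{\epsilon r}{10}.
\]
A charge at $j$ falls under case (a), and increases $\Psi$ by at least
\[
\epsilon r\Big( r-\tfrac{9r}{8}\big(\tfrac34+\epsilon\big) \Big)
> \frac{\epsilon r}{10}.
\]
Other charges leave $\Psi$ unchanged. There are therefore at most
$640r\log\Theta$ charges at indices in $J \cup \{j\}$.

Finally, fix $i \notin J \cup \{j\}$. A charge at $i$ falls under case (b), and
increases $\log W^*_{ij}$ by at least $\epsilon/2$. A charge at $j$ decreases
it by at most $\epsilon$, and no other charge affects it. So there are at most
$(1280r+64)\log\Theta$ charges at $i$. In total, table $j$ is charged at most
$1344N^2\log\Theta$ times, and $j$ is never returned.
\finpf

\begin{thm}[search] \label{search}
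Given a $1$-oracle and an integer bound $R \ge 2$ on the spread of $\xi$, a
deterministic algorithm makes the oracle halt. The number of calls, and the
time spent outside the oracle, are at most $(N\log_2R)^{O(\log N)}$.
\end{thm}

\pf
Starting from $r=1$, use Lemma \ref{amplify} to turn an $r$-oracle into a
$(\lfloor 9r/8 \rfloor+1)$-oracle, passing the bound on the spread down with
each call. After $O(\log N)$ levels we have $r \ge N$. Call this last oracle
at $z=0$. All the spreads that arise are at most $RN^{O(\log N)}$, so each
level multiplies the work by a polynomial in $N$ and $\log R$. The call ends
within the stated time. It cannot return an index, so the original oracle must
have halted.
\finpf

Applying this with $N=2k+1$ and $R=\lceil\log_2\Lambda\rceil$ to the procedure
of Theorem \ref{trial} (trial) gives the following result.

\begin{cor}[reaching the target] \label{reach}
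For any subspace $L$ and any $\mu \ge c_0n$, an approximate target can be
computed in $(n+\log\log\mu)^{O(\log n)}$ operations.
\end{cor}

\section{The main result}
It remains to relate the parameter $\mu$ to the distance to ill-posedness.

\begin{thm}[doubly logarithmic condition bound] \label{main}
There is a deterministic algorithm that, given a product $K \subset \R^n$ of
second-order cones and a real $m \times n$ matrix $A$ with $m<n$ and
$\rho(A)>0$, solves one of the two systems {\rm (\ref{systems})} in
\[
\big(n+\log\log C(A)\big)^{O(\log n)}
\]
operations. The algorithm does not need to know $C(A)$.
\end{thm}

\pf
Write $\rho=\rho(A)$ and $C=C(A)$. We have $C \ge 1$, since the zero map is a
limit of well-posed maps. We claim that the kernel of $A$ or the range of $A^T$
contains a point $x \in e+K$ with $\ip{e}{x} \le 3nC$.

Suppose $A$ is well-posed. Renegar's formula \cite{Ren95}, which is the
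unstructured case of the main theorem of \cite{Lew04}, states that
\[
\frac{1}{\rho} = \sup_{\|b\| \le 1}~\inf\{\|x\| : x \in K,~Ax=b\}.
\]
So there is a point $x' \in K$ with $Ax'=-Ae$ and $\|x'\| \le 2C\|e\|$, and we
take $x=e+x'$.

Suppose $A$ is not well-posed. Then $\|Ax\| \ge \rho\|x\|$ for all $x \in K$.
Otherwise a rank-one perturbation of norm less than $\rho$ would put a point of
$\inte K$ in the kernel. As $m<n$, an arbitrarily small further perturbation
vanishing at that point would make the map surjective, and hence well-posed,
contrary to the definition of $\rho$. It follows that the compact convex set
$\{Ax : x \in K,~\ip{e}{x}=1\}$ lies at distance at least $\rho/\|e\|$ from the
origin. Separation gives a vector $y$ with $\|y\| \le \|e\|/\rho$ and
$A^Ty-e \in K$. Taking $x=A^Ty$ proves the claim.

The algorithm starts with $\mu=c_0n$ and squares $\mu$ repeatedly. For each
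value it applies Corollary \ref{reach} to both subspaces, and tests whether
$\tilde x-e \in \inte K$. By Lemma \ref{interior} (interior solutions), one
test succeeds once $\mu \ge 12nC$, which takes $O(\log\log C)$ squarings.
\finpf

For rational data we can remove all assumptions on conditioning. We use a
standard bound from real algebraic geometry \cite{Bas10}: if a system of
quadratic equations and weak inequalities with rational coefficients, of binary
length $B \ge 2$, has a real solution, then it has one of norm at most
$2^{2^{B^{O(1)}}}$.

\begin{thm}[exact feasibility] \label{exact}
Consider systems $Ax=b$, $x \in K$, where $K$ is a product of second-order
cones and the data are rational, of binary length $B$.
\begin{enumerate}
\item[{\rm (i)}]
Feasibility can be decided in $B^{O(\log B)}$ operations, and in time
$B^{O(\log B)}$ on a Turing machine with an oracle for $\PosSLP$.
\item[{\rm (ii)}]
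The feasibility problem lies in
$\mathrm{NP}^{\PosSLP} \cap \mathrm{coNP}^{\PosSLP}$.
\item[{\rm (iii)}]
If the system has a solution in $\inte K$, then such a solution is computed
from the constant $1$ by a straight-line program with $B^{O(1)}$ operations
$+,-,\times,\div$.
\end{enumerate}
\end{thm}

\pf
We choose in turn three numbers $R_1,R_2,\mu$ of the form $2^{2^q}$, where each
exponent $q$ is a sufficiently large fixed polynomial in $B$. Such a number is
computed by $q$ squarings, and is defined by $q+1$ short quadratic equations.
The bound just quoted therefore also applies to systems involving the numbers
already chosen.

Choose $R_1$ so that a feasible system has a solution with $\ip{e}{x}<R_1$. If
the system is infeasible, we can separate $b$ from the compact convex set
$\{Ax : x \in K,~\ip{e}{x} \le R_1\}$. This gives a solution $(y,\lambda)$ of
\[
A^Ty+\lambda e \in K, \qquad \lambda \ge 0, \qquad
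\ip{b}{y}+\lambda R_1 \le -1.
\]
Choose $R_2$ so that there is then a solution with $\|y\|_1 \le R_2$. In that
case every $x \in K$ with $\ip{e}{x} \le R_1$ satisfies $\ip{y}{Ax-b} \ge 1$,
and so $\|Ax-b\|_\infty \ge 1/R_2$. Thus the original system is feasible if and
only if there exist $x \in \inte K$ and $t>0$ with
\[
\ip{e}{x}<R_1t, \qquad\qquad R_2\|Ax-tb\|_\infty<t.
\]
The variable $t$ and the $2m+1$ slack variables form $m+1$ further blocks with
$d=0$. The condition then takes the form $L \cap \inte K' \ne \emptyset$, for a
subspace $L$ and a product of second-order cones $K'$.

Choose $\mu$ so that, whenever this condition holds, $L$ and $K'$ satisfy the
hypothesis of Lemma \ref{interior}. For any approximate target $\tilde x$, the
original system is now feasible exactly when $\tilde x-e \in \inte K'$.
Corollary \ref{reach} gives the first claim in (i). For the second, as in
\cite{All09}, we represent each number as a quotient of two integers given by
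straight-line programs, and answer comparisons using the oracle.

For (ii), a nondeterministic machine guesses a vector $z$ of polynomial length
and runs one trial (Theorem \ref{trial}), rejecting if it returns an index. The
guess $z=\xi$ yields an approximate target, and every approximate target
decides feasibility correctly.

For (iii), use the subspace defined by $Ax=(t_1+t_2)b$ and the cone
$K \times \R^2_+$, with $\mu$ chosen in the same way. The trial for $z=\xi$ and
Lemma \ref{interior} produce an interior point, which we divide by $t_1+t_2$.
Listing the arithmetic operations performed in this run gives the required
program.
\finpf

\begin{cor}[equivalence with sign testing]
Exact feasibility of rational second-order cone programs can be decided in
quasi-polynomial time on a Turing machine if and only if $\PosSLP$ can.
\end{cor}

\pf
One direction is Theorem \ref{exact}(i). The other is the reduction of Tarasov
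and Vyalyi \cite{Tar08}, which we recall to show that second-order cones
suffice. By the identity
\[
2(a-a')(b-b')=(a+b)^2+(a'+b')^2-(a+b')^2-(a'+b)^2,
\]
an integer given by a straight-line program can be written as $V_1-V_2$, where
$V_1$ and $V_2$ are computed from $0$ and $1$, in linearly many steps, by
addition and the map $t \mapsto t^2/2$. Relaxing each assignment to an
inequality expresses $V_i$ as the minimum of a strictly feasible second-order
cone program. By duality, $V_1$ is also the attained maximum of the dual
program. Hence $V_1 \ge V_2$ exactly when some feasible value of that dual is
at least some feasible value of the program for $V_2$. This is a second-order
feasibility problem.
\finpf

\begin{note}
{\rm
Only Theorem \ref{search} has a superpolynomial cost. A search polynomial in
$N$ and $\log R$ would make the bounds in Theorems \ref{main} and \ref{exact}
polynomial. The restriction to second-order cones enters because each block
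has just two scales, both numbers. For a larger semidefinite block, at least
one of their counterparts is a matrix, whose eigenvectors may have to be known
to exponentially many digits. We leave both questions open.
}
\end{note}

\end{document}
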